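\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}
\title[Poisson spacings]{Poisson spacings for the eigenvalues of Maass forms
on certain arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of Maass cusp forms on explicit sequences of
arithmetic surfaces have Poisson statistics on the scale of the mean spacing.
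The basic examples are the Fermat quotient curves $y^n=x(1-x)^m$, uniformized
by subgroups of the modular group, where $m\to\infty$ and $\log m=o(\log n)$.
In every interval above $1/4$, any fixed number of consecutive spacings become
independent and exponentially distributed. The same holds for a family of
cyclic covers of any finite volume hyperbolic surface with at least three
cusps. The result is unconditional and involves no average over surfaces. The
limit is that of large volume; the high energy limit on a fixed surface remains
open.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\PSL(2,\R)$ be a cofinite Fuchsian group with $l\ge3$ cusps,
and let $P_1,\ldots,P_l$ be the parabolic generators in a standard
presentation. We call a surjective homomorphism
$\omega=(\omega_1,\omega_2):\Gamma\to\Z^2$ \emph{admissible} if the vectors
$c_a:=\omega(P_a)$ are primitive and pairwise non-parallel. Such homomorphisms
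always exist; see section \ref{modes}. For positive integers $n$ and $m$, the
group
\begin{align*}
\Gamma_{n,m}:=\{\gamma\in\Gamma:\ \omega_1(\gamma)+m\,\omega_2(\gamma)\equiv0
\pmod n\}
\end{align*}
is normal in $\Gamma$, with cyclic quotient of order $n$. The basic example is
$\Gamma=\Gamma(2)$, with $\Gamma\backslash\h=\C-\{0,1\}$ and with $\omega_1$,
$\omega_2$ the winding numbers about $0$ and $1$. Then $\Gamma_{n,m}$ has index
$6n$ in $\PSL(2,\Z)$ and uniformizes the punctured curve $y^n=x(1-x)^m$.

Our motivation is the conjecture of arithmetic quantum chaos
\cite{BGGS92,BSS92}. It predicts that the Laplace eigenvalues of an arithmetic
surface are spaced like a Poisson process, although the geodesic flow is
chaotic. Jorgenson, Smajlovi\'c and Then \cite{JST14} tested this on the
moonshine groups $\Gamma_0(5)^+$ and $\Gamma_0(6)^+$. They proved a Weyl's law,
used it to unfold several thousand computed eigenvalues, and observed that the
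spacings are exponentially distributed and that two consecutive spacings are
independent.

The rigorous results concern much longer scales. Luo and Sarnak \cite{LS94}
proved a lower bound for the number variance, and Rudnick \cite{Ru05} proved a
central limit theorem for smoothed counts. Both use the trace formula, and both
need windows that contain a power of $\lambda$ many eigenvalues; see
\cite{Sa03} for a survey. To our knowledge, the Poisson law for spacings has
not been established for any hyperbolic surface, or for any sequence of them.
Here we establish it for the groups $\Gamma_{n,m}$.

Put $e(x)=e^{2\pi ix}$. For $\theta\in\R^2$, let $\Delta(\theta)$ be the
non-negative Laplacian on $\Gamma\backslash\h$ twisted by the character
$\chi_\theta(\gamma)=e(\theta\cdot\omega(\gamma))$. For almost every $\theta$
this character is non-trivial at all cusps, so that the spectrum is discrete.
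Define
\begin{align*}
\M(\lambda):=\int_{[0,1]^2}\#\{\text{eigenvalues of $\Delta(\theta)$ in
$[0,\lambda]$}\}\,d\theta,
\end{align*}
and write $\M(I)$ for the increment of $\M$ over an interval $I$. We will see
that $\M$ is locally absolutely continuous and strictly increasing on
$(1/4,\infty)$. Our main result is as follows.

\begin{theorem}[Poisson law for $\Gamma_{n,m}$]\label{main}
Fix $\Gamma$, an admissible $\omega$, and a compact interval
$I\subset(1/4,\infty)$ of positive length. Let $(n,m)$ run through any sequence
with
\begin{align}\label{range}
m\to\infty,\qquad\frac{\log m}{\log n}\to0.
\end{align}
Let $\lambda_1<\cdots<\lambda_N$ be the distinct eigenvalues in $I$ of Maass
cusp forms on $\Gamma_{n,m}$, and put
\begin{align*}
u_i=\frac n2\M(\lambda_i),\qquad s_i=u_{i+1}-u_i.
\end{align*}
Then $N\sim\frac n2\M(I)$, and all but $o(N)$ of the $\lambda_i$ have
multiplicity exactly two. For every $k\ge1$ and all $x_1,\ldots,x_k\ge0$,
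\begin{align*}
\frac1N\#\{i\le N-k:\ s_i>x_1,\ s_{i+1}>x_2,\ \ldots,\ s_{i+k-1}>x_k\}
\longrightarrow e^{-(x_1+\cdots+x_k)}.
\end{align*}
\end{theorem}

The cases $k=1$ and $k=2$ are the two statistics computed in \cite{JST14}. The
multiplicity two is forced by complex conjugation. For $\Gamma(2)$ it
disappears when the forms are separated by their parity under
$z\mapsto-\bar z$.

\begin{corollary}[Poisson law for Fermat quotients]\label{fermat}
Under \eqref{range}, the limit law of Theorem \ref{main} holds for the
eigenvalues in $I$, counted with multiplicity, of the even Maass cusp forms on
the arithmetic surfaces $y^n=x(1-x)^m$. The same is true of the odd forms.
\end{corollary}

Theorem \ref{main} does not prove the conjecture in its original form, in which
the surface is fixed and $\lambda\to\infty$. Here the volume grows, and the
mechanism is a large abelian group of symmetries, not the Hecke operators. In
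particular, the theorem also holds for non-arithmetic $\Gamma$.

The proof makes no use of the trace formula. The spectrum of $\Gamma_{n,m}$ is
the union of the spectra of $\Delta(j/n,mj/n)$, $0\le j<n$. These characters
lie on $m$ parallel segments, so locally the spectrum is a superposition of
about $m$ arithmetic progressions. That independent superpositions lead to a
Poisson law is a classical principle; compare Berry and Tabor \cite{BT77}, and
the theorems of Sinai \cite{Si91} and Major \cite{Ma92} on lattice points near
random curves. Our curves are the level sets of the eigenvalues of
$\Delta(\theta)$. They are neither random nor explicit, and the main task is to
prove that the progressions are independent. We do this by continuing an
eigenvalue along a line of characters until a cusp opens, and by reading off a
scattering coefficient from the singularity there.

The decomposition into characters was used for Fermat curves by Phillips and
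Sarnak \cite{PS91}. The behavior of eigenvalues as a cusp opens was studied by
Selberg \cite{Se90}, in \cite{PS91}, and by Bruggeman \cite{Br94}. The extended
scattering coefficient of section \ref{scat} and relations of the type
\eqref{quant} are modeled on \cite{Br94,BFM13}. The cut-off Laplacian is due to
Lax and Phillips \cite{LP76} and Colin de Verdi\`ere \cite{CdV83}.

Section \ref{prelim} contains background material. In section \ref{bands} we
study the eigenvalues as functions of $\theta$. Theorem \ref{main} and
Corollary \ref{fermat} are proved in section \ref{proof}, and section
\ref{remarks} discusses their scope.

\section{Preliminaries}\label{prelim}

\subsection{Modes and walls}\label{modes}

Any vectors $c_a\in\Z^2$ with sum zero come from a homomorphism $\omega$. To
obtain an admissible one, take $c_a=(k_a,1)$ for $a<l$, where the $k_a$ are
distinct, include $0$ and $1$, and have sum coprime to $l-1$.

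At the cusp $a$ we use the coordinate $z=x+iy$ in which $P_a$ is
$z\mapsto z+1$. Fix $Y$ such that the regions $y>Y/2$ are disjoint embedded
cusps of $X=\Gamma\backslash\h$, and let $X_Y$ be the complement of the regions
$y>Y$. Choose a closed $\R^2$-valued one-form $\eta$ with periods $\omega$
which equals $c_a\,dx$ for $y>Y/2$ in the cusp $a$. Multiplication by
$e(\int\theta\cdot\eta)$ identifies $\Delta(\theta)$ with the operator on
$L^2(X)$ defined by the form
\begin{align*}
q_\theta(u)=\int_X|du+2\pi i\,u\,\theta\cdot\eta|^2.
\end{align*}

A \emph{mode} is a pair $\m=(a,k)$ with $k\in\Z$. We write $u_\m(y)$ for the
$k$-th Fourier coefficient of $u$ at the cusp $a$, and we put
$\alpha_\m(\theta)=k+c_a\cdot\theta$. The contributions of this mode above
height $Y$ to $q_\theta(u)$ and to $\|u\|^2$ are
\begin{align}\label{modeform}
\int_Y^\infty\big(|u_\m'|^2+4\pi^2\alpha_\m^2|u_\m|^2\big)\,dy
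\qquad\text{and}\qquad\int_Y^\infty|u_\m|^2\,\frac{dy}{y^2}.
\end{align}
The line $\alpha_\m=0$ in $\R^2$ is the \emph{wall} of $\m$. By admissibility,
distinct modes have distinct walls, parallel walls belong to the same cusp, and
every wall meets $\Z^2$. A \emph{corner} is a point on two or more walls. The
corners form a discrete set. For real $x$, let $\|x\|$ be the distance from $x$
to $\Z$.

\begin{lemma}\label{count}
The number of $L^2$-eigenvalues of $\Delta(\theta)$ in $(1/4,\Lambda]$ is
\begin{align*}
\ll_\Lambda1+\sum_{a:\ c_a\cdot\theta\notin\Z}\log\frac1{\|c_a\cdot\theta\|}.
\end{align*}
Off the walls, the same bound holds for $[0,\Lambda]$. Moreover, $\M$ is finite,
and it is strictly increasing on $(1/4,\infty)$.
\end{lemma}
\begin{proof}
An $L^2$-eigenfunction with eigenvalue above $1/4$ vanishes in every mode with
$\alpha_\m=0$, so these modes may be discarded. We use Neumann bracketing. The
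compact part $X_Y$ contributes $O_\Lambda(1)$. By \eqref{modeform}, a mode
contributes nothing from the range $y\ge\sqrt\Lambda/|\alpha_\m|$, and by
scaling it contributes $O_\Lambda(1)$ from each dyadic interval below that
height. This proves the bound, which is integrable in $\theta$.

Let $\lambda=1/4+r^2$, and let $\psi\ne0$ be smooth with support in $[1,2]$. For
large $L$, the function with the single Fourier coefficient
$u_\m=y^{1/2+ir}\psi(L^{-1}\log y)$ satisfies
$\|(\Delta(\theta)-\lambda)u\|\ll(L^{-1}+\alpha_\m^2e^{4L})\|u\|$. Hence a given
neighborhood of $\lambda$ meets the spectrum for all $\theta$ close enough to a
wall. This proves the last assertion.
\end{proof}

Write $\lambda=1/4-\nu^2$. In a mode with $\alpha_\m=\alpha$, the eigenvalue
equation is $f''=(4\pi^2\alpha^2-\lambda y^{-2})f$. It has the solutions
\begin{align*}
f_\pm(y)=y^{1/2\pm\nu}\sum_{j\ge0}\frac{(\pi\alpha y)^{2j}}
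{j!\,\Gamma(j+1\pm\nu)},
\end{align*}
which are entire in $(\alpha,\nu)$ and have Wronskian
$f_-f_+'-f_-'f_+=\frac2\pi\sin\pi\nu$. If $\alpha\ne0$ is real and
$\nu\notin\Z$, the decaying solution $\sqrt yK_\nu(2\pi|\alpha|y)$ is a multiple
of
\begin{align}\label{decay}
f_--(\pi|\alpha|)^{2\nu}f_+.
\end{align}
By a Puiseux series we mean a convergent Laurent series in some $t^{1/q}$ with
finitely many negative powers.

\begin{lemma}\label{transc}
Let $\nu(t)$ be a Puiseux series which is not a rational constant. Then
$t^{2\nu(t)}$ is not a root of any non-zero polynomial whose coefficients are
Puiseux series.
\end{lemma}
\begin{proof}
Suppose it is, and let all the series be in $t^{1/q}$. Choose a small $t$ at
which $\nu(t)\notin\Q$ and the leading coefficient is non-zero. Continuation
$qj$ times around the origin shows that $t^{2\nu(t)}e(2qj\nu(t))$ is a root for
each $j\in\Z$. These numbers are distinct, which is impossible.
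\end{proof}

\subsection{Cut-off Laplacians}\label{cutoff}

Let $S$ be a finite set of modes. Let $\HH_S$ be the space of functions $u$
such that $u_\m=0$ above height $Y$ for $\m\in S$, the modes outside $S$ have no
jump at height $Y$, and
\begin{align*}
\|u\|_{H^1(X_Y)}^2+\sum_{\m=(a,k)\notin S}\int_Y^\infty
\big(|u_\m'|^2+(1+k^2)|u_\m|^2\big)\,dy<\infty.
\end{align*}
For $\m\in S$, values at $Y$ are taken from below, and jumps are ignored in
$q_\theta$. Let $\HH_S^0$ be the subspace on which $u_\m(Y)=0$ for $\m\in S$.
The space $\HH_S$ embeds compactly in $L^2(X)$, and $q_\theta$ is a bounded
form on it which is polynomial in $\theta$.

Suppose that $\theta$ lies on no wall other than those of $S$. Then
$q_\theta+\|\cdot\|^2$ defines an equivalent norm on $\HH_S$, locally uniformly
in $\theta$. So $q_\theta$ on $\HH_S^0$ defines a non-negative self-adjoint
operator $\Delta_S(\theta)$ with compact resolvent, and
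$\Delta_\emptyset(\theta)=\Delta(\theta)$. By the theorem of Rellich and Kato
\cite[VII, Theorem 3.9 and Remark 4.22]{Ka76}, along any segment of such
$\theta$ the eigenvalues and orthonormal eigenfunctions of $\Delta_S(\theta)$
are given by countably many real analytic functions. A simple eigenvalue is
locally analytic in both variables $\theta_1,\theta_2$. Put
\begin{align*}
V_S(\theta,\lambda)=\{u\in\HH_S:\ q_\theta(u,\phi)=\lambda\langle u,\phi\rangle
\ \text{ for all }\phi\in\HH_S^0\}.
\end{align*}
This is the kernel of a Fredholm operator which depends holomorphically on
$(\theta,\lambda)$. Continuing the modes in $S$ beyond $Y$ by their
differential equation identifies $V_S(\theta,\lambda)$ with the space of
solutions of $\Delta(\theta)u=\lambda u$ on $X$ which decay in the cusps, apart
from the modes in $S$.

\subsection{The scattering coefficient}\label{scat}

Let $Q$ be a point on the wall of $\m=(a,k)$ which is not a corner, let
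$S=\{\m\}$, and let $\theta$ be near $Q$. If $\lambda=1/4-\nu^2$ is not an
eigenvalue of $\Delta_S(\theta)$, then $V_S(\theta,\lambda)$ is spanned by a
unique $u$ with $u_\m(Y)=1$. For $\nu\notin\Z$, write $u_\m=Af_-+Bf_+$ and put
\begin{align*}
\Phi_\m(\theta,\nu)=A/B.
\end{align*}
The functions $A$ and $B$ are holomorphic at such points. By analytic Fredholm
theory, they are meromorphic for $\theta$ in a complex neighborhood of $Q$ and
$\nu\in\C$.

For $\theta=Q$ and real $\nu>1/2$, the function $u$ is a multiple of the
Eisenstein series at $s=1/2+\nu$. The formula for its constant term
\cite[Chapter 8]{He83} gives
\begin{align}\label{dirichlet}
\Phi_\m(Q,\nu)=\frac{\sqrt\pi\,\Gamma(\nu)\Gamma(1-\nu)}
{\Gamma(1/2+\nu)\Gamma(1+\nu)}\sum_C\frac{R_a(C,Q)}{C^{1+2\nu}},
\qquad R_a(C,Q)=\sum_{\gamma}\overline{\chi_Q(\gamma)}.
\end{align}
Here $C$ runs over the discrete set of positive lower left entries of $\Gamma$
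in the coordinate of the cusp $a$, and $\gamma$ runs over the finitely many
double cosets of $\langle P_a\rangle$ with that entry. For real $\nu>1/2$,
$\nu\notin\Z$, we have $B\ne0$ at $Q$, so $\Phi_\m(\cdot,\nu)$ is analytic near
$Q$.

Each $R_a(C,\cdot)$ is a trigonometric polynomial on the wall, and it is
positive at the integer points. Since the elements outside
$\langle P_a\rangle$ generate $\Gamma$, and $\omega$ is surjective,
\begin{align}\label{trivial}
R_a(C,Q)=R_a(C,0)\ \text{ for all }C\quad\Longleftrightarrow\quad Q\in\Z^2.
\end{align}
In particular, on each wall some $R_a(C,\cdot)$ is not constant.

\subsection{Subanalytic sets}\label{tame}

We say \emph{definable} for globally subanalytic. This class contains the
restrictions of real analytic functions to compact boxes, and it is closed under
algebraic and Boolean operations and projections. We use the following facts;
see \cite{DM96} for (i)--(iii) and \cite[Chapter 5]{YC04} for (iv).
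\begin{enumerate}
\item[(i)] A definable set is a finite union of analytic cells. In a definable
family, the number of connected components is bounded.
\item[(ii)] A positive definable function of $\tau>0$ is at least $\tau^C$ for
some integer $C$ and all small $\tau$.
\item[(iii)] (\L ojasiewicz) If $f$ and $g$ are continuous and definable on a
compact set, and $g$ vanishes wherever $f$ does, then $|f|\gg|g|^q$ for some
$q$.
\item[(iv)] In a bounded definable family, the sets of dimension at most $d$
can be covered by $O(\tau^{-d})$ balls of radius $\tau\le1$, uniformly.
\end{enumerate}

\section{Eigenvalues as functions of the character}\label{bands}

We first show that an eigenvalue cannot be continued along a whole line. The
reason is that each wall it crosses forces one more Fourier coefficient of the
eigenfunction to vanish.

\begin{proposition}\label{branch}
Let $\theta(t)=P+tv$ with $v\ne0$. Let $\lambda(t)$ be a real analytic
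eigenvalue of $\Delta(\theta(t))$ on an interval where the line meets no wall,
and assume that $\lambda$ is not a constant $\le1/4$. Let $J\subseteq\R$ be the
largest open interval to which $\lambda$ extends as a real analytic function.
\begin{enumerate}
\item[(a)] For all but countably many $t\in J$, the number $\lambda(t)$ is an
eigenvalue of $\Delta(\theta(t))$ with one and the same multiplicity $d\ge1$.
\item[(b)] $J\ne\R$.
\item[(c)] Let $t_0$ be a finite endpoint of $J$, and let $S$ be the set of
modes whose walls contain $\theta(t_0)$. Then $\lambda(t)$ is an eigenvalue of
$\Delta_S(\theta(t))$ for only countably many $t\in J$ near $t_0$, and
$|S|\ge d$.
\end{enumerate}
\end{proposition}
\begin{proof}
For a finite set $Z$ of modes and $\theta(t)$ off the walls, let $E_Z(t)$ be
the space of $u\in\ker(\Delta(\theta(t))-\lambda(t))$ with $u_\m\equiv0$ for all
$\m\in Z$.

Fix $t_0\in J$, and let $S$ be the set, possibly empty, of modes whose walls
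contain $\theta(t_0)$. The space $V(t)=V_S(\theta(t),\lambda(t))$ is the kernel
of a holomorphic Fredholm family in one variable. Hence there are holomorphic
functions near $t_0$ whose values form a basis of $V(t)$ for $t\ne t_0$. The
subspace $E_{Z\cup S}(t)$ is cut out by the vanishing of finitely many Cauchy
data, which are analytic in $t$. Therefore its dimension is constant on a
two-sided punctured neighborhood of $t_0$. We claim that
\begin{align}\label{vanish}
E_\emptyset(t)=E_S(t)\quad\text{for all but countably many $t$ near $t_0$.}
\end{align}

To prove this, work on one side of $t_0$. There $\nu(t)=\sqrt{1/4-\lambda(t)}$
is a power series in $|t-t_0|^{1/2}$, and it is not a rational constant. Close
to $t_0$ it is not an integer, and it is either always real or always purely
imaginary. For $u\in V(t)$ and $\m\in S$, write $u_\m=A_\m f_-+B_\m f_+$. This
defines linear maps $A,B:V(t)\to\C^S$ whose matrix entries are Puiseux series
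in $|t-t_0|$. Let $D$ be the diagonal matrix with entries
$(\pi|c_a\cdot v|)^{2\nu}$ for $(a,k)\in S$. By \eqref{decay},
\begin{align*}
E_S(t)=\ker A\cap\ker B,\qquad E_\emptyset(t)=\ker(B+zDA)\ \text{ with }\
z=|t-t_0|^{2\nu(t)}.
\end{align*}

Now fix $t$ and treat $z$ as a free parameter. Take $z$ real if $\nu$ is real,
and $|z|=1$ if $\nu$ is imaginary. For $u,\tilde u\in V(t)$, Green's formula
gives
\begin{align*}
\sum_{\m\in S}\big(u_\m\overline{\tilde u_\m'}-u_\m'\overline{\tilde u_\m}
\big)(Y)=0.
\end{align*}
If $u\in\ker(B+zDA)$ and $\tilde u\in\ker(B+\tilde zDA)$, this becomes
\begin{align*}
(z-\tilde z)\langle DAu,A\tilde u\rangle=0\quad(\nu\text{ real}),\qquad
(1-z\bar{\tilde z})\langle Au,A\tilde u\rangle=0\quad(\nu\text{ imaginary}).
\end{align*}
In the first case $D$ is positive; in the second we used $\bar f_\pm=f_\mp$ and
that $D$ is unitary. So the subspaces $A(\ker(B+zDA))$ are mutually orthogonal
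for a suitable inner product on $\C^S$, and all but finitely many are zero. For
the other values of $z$, the rank of $B+zDA$ is the codimension $r$ of $E_S(t)$
in $V(t)$. Thus some $r\times r$ minor of $B+zDA$ is a non-zero polynomial in
$z$ with Puiseux coefficients. By Lemma \ref{transc}, substituting
$z=|t-t_0|^{2\nu(t)}$ gives a non-zero analytic function of $t$. Outside its
zeros we have $E_\emptyset(t)=E_S(t)$, which proves \eqref{vanish}.

By \eqref{vanish}, $E_Z(t)=E_{Z\cup S}(t)$ for all but countably many $t$ near
$t_0$. Since $J$ is connected, $\dim E_Z(t)$ equals a constant $d_Z$ outside a
countable subset of $J$, and $d_Z=d_{Z\cup S}$. Taking $Z=\emptyset$ gives (a).

Suppose that $J=\R$, and choose $a$ with $c_a\cdot v\ne0$. The line crosses
every wall of the cusp $a$, so $d_Z=d_\emptyset$ for every finite set $Z$ of
modes at $a$. For $t$ outside a countable set, the eigenfunctions then vanish
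identically in this cusp, hence on $X$. This contradicts $d\ge1$ and proves
(b).

In (c), the eigenvalues of $\Delta_S(\theta(t))$ are given by countably many
analytic functions on a full neighborhood of $t_0$. If $\lambda$ agreed with
one of them at uncountably many points, it would extend across $t_0$. This
gives the first assertion. If $d>|S|$, then for all but countably many $t$ some
non-zero eigenfunction has $u_\m(Y)=0$ for all $\m\in S$. Its truncation is an
eigenfunction of $\Delta_S(\theta(t))$, contrary to the first assertion.
\end{proof}

\begin{corollary}\label{simple}
No number greater than $1/4$ is an eigenvalue of $\Delta(\theta)$ for all
$\theta$ in a segment that avoids the walls. For almost every $\theta$, all
eigenvalues of $\Delta(\theta)$ above $1/4$ are simple.
\end{corollary}
\begin{proof}
A constant extends to $\R$, so the first assertion follows from (b). On a line
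without corners, (b) and (c) give $d=1$. All but countably many lines in a given
direction have no corners, so Fubini's theorem gives the second assertion.
\end{proof}

Next we show that the singularity at the end of $J$ determines the scattering
coefficient.

\begin{lemma}\label{ends}
Let $Q+tv$ and $\tilde Q+t\tilde v$ be lines without corners. Suppose that
Proposition \ref{branch} applies to the same function $\lambda(t)$ on both, and
that $0$ is an endpoint of $J$. Let $\m=(a,k)$ and
$\tilde\m=(\tilde a,\tilde k)$ be the modes whose walls contain $Q$ and
$\tilde Q$. Then, as meromorphic functions of small $t$ and of $\nu\in\C$,
\begin{align}\label{samephi}
|c_a\cdot v|^{2\nu}\,\Phi_\m(Q+tv,\nu)
=|c_{\tilde a}\cdot\tilde v|^{2\nu}\,\Phi_{\tilde\m}(\tilde Q+t\tilde v,\nu).
\end{align}
\end{lemma}
\begin{proof}
We may assume that $0$ is the left endpoint. For small $t>0$ we have
$\lambda'(t)=(\partial_tq_{Q+tv})(u)$ with $u$ a normalized eigenfunction. By
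\eqref{modeform}, the mode $\m$ above height $Y$ makes a non-negative
contribution, and the rest contributes $O(1+\lambda)$. Hence
$\lambda'\ge-C(1+\lambda)$, and $\lambda(t)\ge0$ has a finite limit as
$t\downarrow0$. Define $\nu(t)\in[0,1/2]\cup i[0,\infty)$ by
$\lambda=1/4-\nu^2$, and let $\nu_0$ be its limit.

By Proposition \ref{branch}(c), for all but countably many small $t>0$ the
eigenfunction spans $V_{\{\m\}}$, and \eqref{decay} gives
\begin{align}\label{quant}
(\pi|c_a\cdot v|\,t)^{2\nu(t)}\,\Phi_\m(Q+tv,\nu(t))=-1.
\end{align}
The same holds on the other line, so \eqref{samephi} holds at these points
$(t,\nu(t))$. If it is not an identity, then the continuous arc $(t,\nu(t))$
lies in the zero set of a non-zero holomorphic function near $(0,\nu_0)$. By
Puiseux's theorem $\nu(t)$ is then a Puiseux series, and by \eqref{quant} so is
$t^{2\nu(t)}$. Since $\lambda$ is not constant, this contradicts Lemma
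\ref{transc}.
\end{proof}

The last result of this section will show that $\theta\mapsto-\theta$ is the
only source of systematic correlation between two of our progressions.

\begin{proposition}\label{rigid}
Let $\mu$ and $\tilde\mu$ be analytic eigenvalues of $\Delta(\theta)$, greater
than $1/4$, on discs $U$ and $\tilde U$ that avoid the walls. Suppose that for
each $\ell$ in a non-empty open set of lines meeting $U$ there is a map
$H_\ell(\theta)=r_\ell\theta+w_\ell$, with $r_\ell\in\R-\{0\}$ and
$w_\ell\in\R^2$ analytic in $\ell$, such that
\begin{align*}
\tilde\mu\circ H_\ell=\mu\quad\text{on }\ell\cap U.
\end{align*}
Suppose also that $\ell\mapsto H_\ell(\ell)$ is a local diffeomorphism. Then
$r_\ell=\pm1$ and $w_\ell\in\Z^2$ for some $\ell$.
\end{proposition}
\begin{proof}
For almost every $\ell$, neither $\ell$ nor $H_\ell(\ell)$ contains a corner.
Continue $\mu$ along $\ell$ to an endpoint $Q$, which exists by Proposition
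\ref{branch}(b). Put $\tilde Q=H_\ell(Q)$, and let $v$ be the direction of
$\ell$. By Lemma \ref{ends},
\begin{align}\label{kappa}
\Phi_\m(Q+tv,\nu)=\kappa^{2\nu}\,\Phi_{\tilde\m}(\tilde Q+tr_\ell v,\nu),
\qquad\kappa=\frac{|r_\ell\,c_{\tilde a}\cdot v|}{|c_a\cdot v|}.
\end{align}
The pair $(\m,\tilde\m)$ is the same for a set of lines of positive measure. We
restrict to a small neighborhood of a density point in this set. There $Q$,
$\tilde Q$ and $\kappa$ extend as analytic functions of $\ell$. So the
conditions that $\tilde Q$ lie on the wall of $\tilde\m$ and that \eqref{kappa}
hold for real $\nu>1/2$, $\nu\notin\Z$, persist for all $\ell$ in the
neighborhood.

Put $t=0$ and compare the Dirichlet series \eqref{dirichlet}. The first
coefficient on the left is non-zero for all but isolated $Q$. So $\kappa$ is a
ratio of two of the countably many numbers $C$, and therefore $\kappa$ is
constant. The coefficients $R_{\tilde a}(C,\tilde Q)$ are then determined by
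$Q$. One of them is a non-constant trigonometric polynomial. Hence $\tilde Q$
stays fixed when $\ell$ rotates about $Q$.

Some $R_a(C,\cdot)$ is also non-constant, so we can choose $Q$ and $\nu$ for
which $\Phi_\m(\cdot,\nu)$ has non-zero derivative along the wall at $Q$. Let
$L$ and $\tilde L$ be the differentials of $\Phi_\m(\cdot,\nu)$ at $Q$ and of
$\Phi_{\tilde\m}(\cdot,\nu)$ at $\tilde Q$. Differentiating \eqref{kappa} at
$t=0$ gives
\begin{align*}
(c_{\tilde a}\cdot v)\,L(v)=\pm\kappa^{2\nu+1}(c_a\cdot v)\,\tilde L(v)
\end{align*}
for an open set of $v$, hence for all $v$. For $v$ along the wall of $\m$, this
gives $c_{\tilde a}\cdot v=0$. Thus $\tilde a=a$ and $r_\ell=\pm\kappa$. It
follows that $H_\ell$ is one and the same map $H(\theta)=r\theta+w$ for all of
our lines through $Q$. These lines sweep out an open subset of $U$, and on it
$\tilde\mu\circ H=\mu$.

Now repeat the first paragraph with the constant family $H_\ell=H$. We obtain a
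wall $W$ such that $H(W)$ is a wall. The two walls are parallel, so they belong
to the same cusp $a$, and
\begin{align*}
\sum_CR_a(C,Q)\,C^{-1-2\nu}=|r|^{2\nu}\sum_CR_a(C,H(Q))\,C^{-1-2\nu}
\end{align*}
for $Q$ in a segment of $W$. The first terms show that $|r|=1$. Hence
$R_a(C,Q)=R_a(C,H(Q))$ for all $C$. These are identities of trigonometric
polynomials, so they hold on all of $W$. Take $Q\in W\cap\Z^2$. By
\eqref{trivial}, $H(Q)\in\Z^2$, and so $w\in\Z^2$.
\end{proof}

\section{Poisson law for $\Gamma_{n,m}$}\label{proof}

All limits in this section are taken along a sequence that satisfies
\eqref{range}.

\subsection{Weyl's law and the decomposition into progressions}

Let $\mathcal D=(0,1/2)\times(0,1)$. Let $\Sigma$ be the set of pairs
$(\theta,\lambda)$ such that $\theta\in\mathcal D$ is off the walls and
$\lambda\in I$ is an eigenvalue of $\Delta(\theta)$. We give each sheet of
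$\Sigma$ the measure $d\theta$. Complex conjugation shows that
$\Delta(\theta)$ and $\Delta(-\theta)$ have the same spectrum, so the total
mass is $\frac12\M(I)$.

By Corollary \ref{simple}, near almost every point $\Sigma$ is the graph of a
simple analytic eigenvalue $\mu$, and $\mu$ is constant on no segment. So
neither $\partial\mu/\partial\theta_2$ nor the curvature of the level curves of
$\mu$ vanishes identically. By analyticity, both are non-zero almost
everywhere. A \emph{box} is a subset of $\Sigma$ of the form
\begin{align*}
\{((\xi,F(\xi,\lambda)),\lambda):\ \xi\in A,\ \lambda\in J\},
\end{align*}
with compact intervals $A$ and $J$, which lies in the graph of such a $\mu$ over
an open disc $U$. We require that $\overline U\subset\mathcal D$, that $\mu$ be
simple and greater than $1/4$ on $\overline U$, and that the derivative and
curvature above have no zeros there. Up to a null set, $\Sigma$ is a countable
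disjoint union of boxes $\beta$. Hence $\M$ is absolutely continuous on $I$,
with
\begin{align*}
\rho(\lambda):=\tfrac12\M'(\lambda)=\sum_{\beta:\ \lambda\in J_\beta}
\int_{A_\beta}|\partial_\lambda F_\beta(\xi,\lambda)|\,d\xi
\end{align*}
almost everywhere.

Put $\theta_j=(j/n,mj/n)$ modulo $\Z^2$. An $L^2$-eigenfunction with eigenvalue
above $1/4$ is a cusp form, so the cuspidal spectrum of $\Gamma_{n,m}$ in $I$ is
the union of the point spectra of the $\Delta(\theta_j)$, $0\le j<n$, in $I$.
Let $\E$ be the part of this multiset for which $0<j<n/2$ and $\theta_j$ is off
the walls.

\begin{lemma}\label{weyl}
The cuspidal spectrum of $\Gamma_{n,m}$ in $I$ consists of two copies of $\E$
and $o(n)$ further eigenvalues, and $|\E|=\frac n2\M(I)+o(n)$.
\end{lemma}
\begin{proof}
We have $c_a\cdot\theta_j\equiv jd_a/n$, where $d_a=c_a\cdot(1,m)$ satisfies
$0<|d_a|\ll m$ for large $m$. So $O(m)$ of the $\theta_j$ lie on walls. By Lemma
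\ref{count}, these and $j=n/2$ contribute $O(m\log n)=o(n)$ eigenvalues. The
other indices pair off as $j$ and $n-j$.

The numbers $jd_a/n$ cover a finite subgroup of $\R/\Z$ evenly. By Lemma
\ref{count}, the $\theta_j$ within distance $\delta$ of the walls contribute
$O(n\delta\log(1/\delta))$ elements to $\E$. Away from the walls, the number of
eigenvalues in $I$ is bounded, and it is locally constant outside a null set.
Finally, the $\theta_j$ become equidistributed in $\R^2/\Z^2$, because
$0<|h_1+mh_2|<n$ eventually for each fixed $h\in\Z^2-\{0\}$. Letting
$\delta\to0$ proves the lemma.
\end{proof}

Given $\eps>0$, we keep finitely many disjoint boxes whose complement in
$\Sigma$ has mass less than $\eps$. After subdividing and shrinking them, we may
assume that their intervals $J_\beta$ are equal or disjoint. Let
$\rho_\eps\le\rho$ be their contribution to $\rho$.

For small $\tau$, let $F_\beta(\tau,\xi,\lambda)$ be the solution $\theta_2$ of
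$\mu(\xi+\tau\theta_2,\theta_2)=\lambda$ which reduces to $F_\beta(\xi,\lambda)$
at $\tau=0$. It is analytic near $[0,\tau_0]\times A_\beta\times J_\beta$, with
$|\partial_\lambda F_\beta|\asymp1$. The points $\theta_j$ lie on the lines
$\theta_1=(b+\theta_2)/m$ with $b\in\Z$. For an index $p=(\beta,b)$ with
$b/m\in A_\beta$, put
\begin{align*}
F_p(\lambda)=F_\beta(1/m,b/m,\lambda),\qquad
\phi_p(\lambda)=\frac nm\big(b+F_p(\lambda)\big).
\end{align*}
If $\lambda\in J_\beta$ and $\phi_p(\lambda)=j\in\Z$, then $\lambda$ is an
eigenvalue of $\Delta(\theta_j)$. We call the set of these $\lambda$ the
\emph{progression} $p$. Its gaps are $\asymp m/n$. For large $m$, different
progressions give different points of $\Sigma$, so their union is a
sub-multiset $\E_\eps$ of $\E$. By Riemann sums,
\begin{align}\label{riemann}
\frac1m\sum_p|F_p'(\lambda)|\longrightarrow\rho_\eps(\lambda)
\end{align}
uniformly, where the sum is over the $p$ with $\lambda\in J_\beta$. Hence
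$|\E_\eps|=n\int_I\rho_\eps+o(n)$, and Lemma \ref{weyl} gives
\begin{align}\label{loss}
|\E|-|\E_\eps|\le(\eps+o(1))\,n.
\end{align}

\subsection{Independence of the progressions}

Fix one of the intervals $J$, and consider only the boxes with $J_\beta=J$.
Implied constants may depend on these boxes and on the size of the sets of
progressions considered. For each $\tau$ we have analytic curves
\begin{align*}
\gamma_\beta(\xi)=\partial_\lambda F_\beta(\tau,\xi,\cdot)\in L^2(J),\qquad
\xi\in A_\beta.
\end{align*}

\begin{lemma}\label{rank}
Fix $k$. For all small $\tau>0$, every arc of $\gamma_\beta$ spans a space of
dimension at least $k$.
\end{lemma}
\begin{proof}
For $P\in U$ and a unit vector $v$ with $\partial_v\mu(P)>0$, define
$T(\xi,\lambda)$ near $(0,\mu(P))$ by $\mu(P+\xi v^\perp+Tv)=\lambda$. Put
\begin{align*}
W(P,v)=\det\big(\partial_\xi^{i-1}\partial_\lambda^jT(0,\mu(P))
\big)_{1\le i,j\le k}.
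\end{align*}
This function is analytic on the connected set of such pairs $(P,v)$. For $v$
parallel to $(\tau,1)$, the function $\partial_\lambda T$ is a constant multiple
of $\partial_\lambda F_\beta$ after an affine change of $\xi$. So if the lemma
fails at $\tau$, then $W(\cdot,v)$ vanishes on an open set, hence on $U$. If it
fails for a sequence $\tau\to0$, then $W\equiv0$.

On the other hand, let $v$ be tangent to the level curve at a point $P_0$. Then
\begin{align*}
\delta^{-2}\big(\mu(P_0+\delta^2\xi v^\perp+\delta tv)-\mu(P_0)\big)
\longrightarrow a\xi+bt^2\qquad(\delta\to0)
\end{align*}
with all derivatives, where $ab\ne0$ because the gradient and the curvature are
non-zero. For the limit function, at a point with $bt>0$, we have
$T=\pm\sqrt{(\lambda-a\xi)/b}$. The determinant is then a non-zero multiple of
the Wronskian of the powers $x^{1/2-i}$, $1\le i\le k$, which has no zeros.
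Hence $W\not\equiv0$.
\end{proof}

Given integers $1\le C_1\le C_2\le\cdots$, call a set of progressions
\emph{free} if, for each $j$ and each subset of size $j$, the Gram determinant
of the corresponding functions $F_p'$ in $L^2(J)$ is at least $m^{-C_j}$. We take
$C_1=1$, so that single progressions are free for large $m$.

\begin{lemma}\label{circuits}
The $C_k$ can be chosen so that, for each $k\ge2$, the number of minimal
non-free sets of size $k$ is $O(m^{k-2})$.
\end{lemma}
\begin{proof}
Fix boxes $\beta_1,\ldots,\beta_k$, not necessarily distinct, and write
$\gamma_i=\gamma_{\beta_i}$. Let $G(\tau,\xi_1,\ldots,\xi_k)$ be the Gram
determinant of the vectors $\gamma_i(\xi_i)$. It is analytic. Let $Z_\tau$ be
its zero set for fixed $\tau$. Let $Z_\tau^*\subseteq Z_\tau$ be the subset on
which the pairs $(\beta_i,\xi_i)$ are distinct and any $k-1$ of the vectors are
linearly independent. We claim that
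\begin{align}\label{dim}
\dim Z_\tau^*\le k-2\quad\text{for all small }\tau>0.
\end{align}

Let $k\ge3$, and suppose that $Z_\tau^*$ contains an analytic hypersurface.
After renumbering, it is locally a graph $\xi_k=\Xi(\xi_1,\ldots,\xi_{k-1})$,
and on it
\begin{align*}
\gamma_k(\Xi)=\sum_{i<k}a_i\,\gamma_i(\xi_i)
\end{align*}
with analytic, nowhere vanishing $a_i$. By Lemma \ref{rank}, applied with $2k$,
we can choose $\xi_1,\ldots,\xi_{k-1}$ one after another so that the $2k-2$
vectors $\gamma_i(\xi_i)$ and $\gamma_i'(\xi_i)$ are independent. Since
$k-1\ge2$, there is a vector $y\ne0$ with $\partial_y\Xi=0$ at this point.
Differentiation gives
$\sum_{i<k}\big((\partial_ya_i)\gamma_i+a_iy_i\gamma_i'\big)=0$, which is a
contradiction.

Let $k=2$. If \eqref{dim} fails for arbitrarily small $\tau$, then by
definability it fails on an interval, and the set of triples
$(\tau,\xi_1,\xi_2)$ with $\tau>0$ small and $\xi\in Z_\tau^*$ has dimension at
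least two. By Lemma \ref{rank}, its projections to $(\tau,\xi_1)$ and to
$(\tau,\xi_2)$ have finite fibers. So it contains the graph of an analytic local
diffeomorphism $(\tau,\xi_1)\mapsto(\tau,\xi_2)$. On this graph,
\begin{align*}
F_{\beta_2}(\tau,\xi_2,\cdot)=r\,F_{\beta_1}(\tau,\xi_1,\cdot)+r_0
\end{align*}
with $r\ne0$ and $r_0$ analytic in $(\tau,\xi_1)$. The map
$(\xi_1+\tau t,t)\mapsto(\xi_2+\tau(rt+r_0),rt+r_0)$ between two parallel lines
has the form $\theta\mapsto r\theta+w$, and it preserves the eigenvalue. After
shrinking the disc and the set of lines, Proposition \ref{rigid} applies. So on
some line this map is $\theta\mapsto\pm\theta$ modulo $\Z^2$. Both points lie in
$\mathcal D$, so they coincide. Since the boxes are disjoint and $\tau$ is
small, $(\beta_1,\xi_1)=(\beta_2,\xi_2)$. This contradiction proves \eqref{dim}.

Suppose that $C_{k-1}$ has been chosen. By section \ref{tame}(ii), there is a
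$C_k$ such that $G(\tau,\xi)\ge\tau^{C_k}$ for small $\tau$ whenever no point of
$Z_\tau$ is at distance less than $\tau^{C_{k-1}+2}$ from $\xi$. Put
$\tau=1/m$. A minimal non-free set gives a point $\xi\in\tau\Z^k$ within this
distance of a point of $Z_\tau$. At $\xi$, the Gram determinants of order $k-1$
are at least $\tau^{C_{k-1}}$, and coordinates that belong to the same box differ
by at least $\tau$. Since these functions are Lipschitz, the nearby point lies
in $Z_\tau^*$. By \eqref{dim} and section \ref{tame}(iv), there are
$O(m^{k-2})$ such points $\xi$.
\end{proof}

\begin{lemma}\label{equi}
For each $k$ there is a $\delta>0$ such that
\begin{align*}
\big|\{\lambda\in J':\ (\phi_{p_1}(\lambda),\ldots,\phi_{p_k}(\lambda))
\in B+\Z^k\}\big|=|J'|\,|B|+O(n^{-\delta}),
\end{align*}
uniformly for free sets $\{p_1,\ldots,p_k\}$, intervals $J'\subseteq J$ and
rectangles $B\subseteq[0,1)^k$.
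\end{lemma}
\begin{proof}
Let $h\in\Z^k-\{0\}$ and $g=|h|^{-1}\sum_ih_iF_{p_i}'$. Freeness gives
$\int_Jg^2\gg m^{-C_k}$. The function $g$ belongs to a fixed analytic family
with compact parameter space, the parameters being $\tau$, the $\xi_i$ and
$h/|h|$. An analytic function that vanishes on an interval vanishes on $J$. So
section \ref{tame}(iii) gives a $q$ such that
\begin{align*}
\int_{J''}g^2\gg\Big(|J''|\int_Jg^2\Big)^q
\end{align*}
for all intervals $J''\subseteq J$, uniformly in the family. With section
\ref{tame}(i), this shows that the set $|g|\le n^{-1/2}$ consists of $O(1)$
intervals of length $O(m^{C_k}n^{-1/q})$. The rest of $J'$ consists of $O(1)$
intervals on which the derivative of $\sum_ih_i\phi_{p_i}$ is monotone and at
least $n^{1/2}/m$ in absolute value. By the first derivative test,
\begin{align*}
\int_{J'}e\Big(\sum_ih_i\phi_{p_i}(\lambda)\Big)d\lambda
\ll m^{C_k}n^{-1/q}+mn^{-1/2},
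\end{align*}
uniformly in $h$. Since $m=n^{o(1)}$, the Erd\H os--Tur\'an--Koksma inequality
completes the proof.
\end{proof}

\subsection{Convergence to a Poisson process}

\begin{proposition}\label{laplace}
Let $\psi:\R\to[0,1]$ be continuous with compact support, and let
$w\in L^1(I)$. Then
\begin{align*}
\int_Iw(\lambda)\prod_{\lambda'\in\E}\big(1-\psi(n(\lambda'-\lambda))\big)
\,d\lambda\longrightarrow
\int_Iw(\lambda)\exp\Big(-\rho(\lambda)\int_\R\psi\Big)\,d\lambda.
\end{align*}
\end{proposition}
\begin{proof}
The product and the exponential lie in $[0,1]$, so we may take $w$ to be the
indicator function of an interval $J'$. By \eqref{loss}, replacing $\E$ by
$\E_\eps$ changes the product only on a set of measure $O_\psi(\eps)+o(1)$.
Replacing $\rho$ by $\rho_\eps$ changes the right side by $O_\psi(\eps)$. It
therefore suffices to treat $\E_\eps$ and $\rho_\eps$, with $J'$ a compact
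interval in the interior of one of the intervals $J$.

Put $g_p(\lambda)=\sum_{\lambda'\in p}\psi(n(\lambda'-\lambda))$. For large $m$
at most one term is non-zero, so $0\le g_p\le1$ and the product is
$\prod_p(1-g_p)$. If $\phi_p(\lambda')=j$ and $\lambda'-\lambda=O(1/n)$, then
\begin{align*}
n(\lambda'-\lambda)=\frac{m\,(j-\phi_p(\lambda))}{F_p'(\lambda)}+O(1/n).
\end{align*}
Say that a set $T$ of progressions is \emph{present} at $\lambda$ if
$g_p(\lambda)\ne0$ for all $p\in T$. This requires $\|\phi_p(\lambda)\|\ll1/m$
for $p\in T$. The error in Lemma \ref{equi} is $o(m^{-k})$, so a free set of
size $k$ is present on a set of measure $O(m^{-k})$. Now cut $J'$ into short
intervals on which the $F_p'$ are nearly constant, and approximate $\psi$ by
step functions. The same lemma gives, uniformly for free $T$ of size $k$,
\begin{align}\label{moment}
\int_{J'}\prod_{p\in T}g_p\,d\lambda=m^{-k}\Big(\int\psi\Big)^k
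\int_{J'}\prod_{p\in T}|F_p'|\,d\lambda+o(m^{-k}).
\end{align}

We must also control the sets which are not free. Call a free set
\emph{critical} if adding one progression can make it non-free. A critical set
contains all but one element of a minimal non-free set. By Lemma
\ref{circuits}, there are $O(m^{k-1})$ critical sets and $O(m^{k-2})$ non-free
sets of size $k$.

Fix $K$, and let $\mathcal B$ be the set of $\lambda\in J'$ at which some
non-free set of size at most $K$ is present. Let $\lambda\in\mathcal B$, and let
$T$ be a free set of size at most $K$, possibly empty, which is present at
$\lambda$. Adding the elements of the non-free set to $T$ one at a time, we see
that $T$ lies in a present critical set of size less than $2K$. Hence
\begin{align}\label{bad}
\int_{\mathcal B}\#\{T\text{ free and present},\ |T|\le K\}\,d\lambda
\ll_K\sum_{1\le k<2K}m^{k-1}m^{-k}\ll_K\frac1m.
\end{align}
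The term $T=\emptyset$ shows that $|\mathcal B|\ll_K1/m$.

Let $\sigma_k$ be the $k$-th elementary symmetric function of the $g_p$. For
$k\le K$, only free sets contribute to $\sigma_k$ outside $\mathcal B$. So
\eqref{moment}, \eqref{bad} and \eqref{riemann} give
\begin{align*}
\int_{J'-\mathcal B}\sigma_k\,d\lambda\longrightarrow
\frac1{k!}\int_{J'}\Big(\rho_\eps(\lambda)\int\psi\Big)^kd\lambda
\qquad(0\le k\le K).
\end{align*}
By Bonferroni's inequalities,
$|\prod_p(1-g_p)-\sum_{k<K}(-1)^k\sigma_k|\le\sigma_K$. Since $\rho_\eps$ is
bounded, letting $K\to\infty$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For the moment, let $\lambda_i$, $u_i$ and $s_i$ refer to the multiset $\E$ in
increasing order. Choose $\lambda\in I$ at random with density proportional to
$\rho$. Then $u=\frac n2\M(\lambda)$ is uniformly distributed in an interval of
length $L=\frac n2\M(I)$, and $|\E|\sim L$ by Lemma \ref{weyl}.

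Proposition \ref{laplace} is a statement about Laplace functionals, with an
arbitrary weight. It shows that the pair formed by $\rho(\lambda)$ and the point
process $\{n(\lambda_i-\lambda)\}$ converges in distribution, and that in the
limit the process is Poisson with intensity $\rho(\lambda)$, conditionally on
that number. Almost surely $\rho(\lambda)>0$, and the increasing maps
$x\mapsto\frac n2(\M(\lambda+x/n)-\M(\lambda))$ converge locally uniformly to
$x\mapsto\rho(\lambda)x$. Hence $\{u_i-u\}$ converges in distribution to the
Poisson process of intensity one.

Let $\psi\in C_c(\R)$ be non-negative with integral one, and let
$f\in C_c([0,\infty)^k)$. Put
\begin{align*}
Z=\sum_i\psi(u_i-u),\qquad
Z_f=\sum_{i\le|\E|-k}\psi(u_i-u)\,f(s_i,\ldots,s_{i+k-1}).
\end{align*}
Both converge in distribution to their analogues for the Poisson process. These
have expectations $1$ and $\int f(x)e^{-x_1-\cdots-x_k}dx$. Since
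$\mathbb EZ\le|\E|/L\to1$, Fatou's lemma gives $\mathbb EZ\to1$. So the
variables $Z$ are uniformly integrable, and so are the $Z_f$, because
$|Z_f|\le\|f\|_\infty Z$. Thus $\mathbb EZ_f$ converges to its Poisson value.
The weights $L\,\mathbb E\psi(u_i-u)$ lie in $[0,1]$ and their average tends to
$1$. Therefore
\begin{align}\label{spacing}
\frac1{|\E|}\sum_{i\le|\E|-k}f(s_i,\ldots,s_{i+k-1})\longrightarrow
\int_{[0,\infty)^k}f(x)\,e^{-x_1-\cdots-x_k}\,dx.
\end{align}

The limit is an absolutely continuous probability measure, so this is the
asserted law for $\E$. In particular, only $o(n)$ of the spacings in $\E$ are
zero. By Lemma \ref{weyl}, the distinct cuspidal eigenvalues of $\Gamma_{n,m}$
in $I$ are obtained from $\E$ by inserting and deleting $o(n)$ points, and all
but $o(n)$ of them have multiplicity two. These changes affect only $o(n)$ of
the $k$-tuples of consecutive spacings, so the theorem follows.
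\end{proof}

\begin{proof}[Proof of Corollary \ref{fermat}]
The reflection $z\mapsto-\bar z$ normalizes $\Gamma(2)$, fixes each of its three
cusps and reverses the orientation. So it changes $\omega$ into $-\omega$, and it
interchanges the forms with characters $\chi_{\theta_j}$ and
$\chi_{\theta_{n-j}}$. By Lemma \ref{weyl}, the even and the odd spectrum in $I$
each consist of one copy of $\E$ and $o(n)$ further eigenvalues. Now apply
\eqref{spacing}.
\end{proof}

\section{Concluding remarks}\label{remarks}

\subsection{Other groups}

Every non-cocompact cofinite Fuchsian group has a subgroup of finite index with
at least three cusps. So every non-compact hyperbolic surface of finite volume
has a sequence of covers with Poisson spacings. This includes all the moonshine
groups of \cite{JST14}; for $\Gamma_0(6)^+$ one may take $\Gamma=\Gamma_0(6)$.
For large $n$ our groups are not congruence groups, because cyclic covers of
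large degree have positive eigenvalues close to zero.

\subsection{Large volume versus large eigenvalue}

Since Theorem \ref{main} holds for every $I$, a diagonal argument shows that it
also holds for $I=[\Lambda,2\Lambda]$ when $\Lambda\to\infty$ slowly enough along
the sequence. We have no rate, because the constants from section \ref{tame} are
not controlled in terms of $I$. This is why the method does not reach a fixed
surface.

\subsection{The range of $m$}

The full strength of the condition $\log m=o(\log n)$ is used only in Lemma
\ref{equi} and its application, where the discrepancy must be smaller than every
power of $1/m$. It is natural to ask whether Theorem \ref{main} holds for almost
all residues $m$ modulo $n$. Our argument does not decide this.

\begin{thebibliography}{BGGS92}

\bibitem[BT77]{BT77} M.~V.~Berry and M.~Tabor, \emph{Level clustering in the
regular spectrum}, Proc. Roy. Soc. London A \textbf{356} (1977), 375--394.

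\bibitem[BGGS92]{BGGS92} E.~Bogomolny, B.~Georgeot, M.-J.~Giannoni and
C.~Schmit, \emph{Chaotic billiards generated by arithmetic groups}, Phys. Rev.
Lett. \textbf{69} (1992), 1477--1480.

\bibitem[BSS92]{BSS92} J.~Bolte, G.~Steil and F.~Steiner, \emph{Arithmetical
chaos and violation of universality in energy level statistics}, Phys. Rev.
Lett. \textbf{69} (1992), 2188--2191.

\bibitem[Br94]{Br94} R.~W.~Bruggeman, \emph{Families of Automorphic Forms},
Birkh\"auser, 1994.

\bibitem[BFM13]{BFM13} R.~Bruggeman, M.~Fraczek and D.~Mayer, \emph{Perturbation
of zeros of the Selberg zeta function for $\Gamma_0(4)$}, Exp. Math.
\textbf{22} (2013), 217--242.

\bibitem[CdV83]{CdV83} Y.~Colin de Verdi\`ere, \emph{Pseudo-laplaciens II}, Ann.
Inst. Fourier \textbf{33} (1983), 87--113.

\bibitem[DM96]{DM96} L.~van den Dries and C.~Miller, \emph{Geometric categories
and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

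\bibitem[He83]{He83} D.~A.~Hejhal, \emph{The Selberg Trace Formula for
$\PSL(2,\R)$, Vol.~2}, Lecture Notes in Math. 1001, Springer, 1983.

\bibitem[JST14]{JST14} J.~Jorgenson, L.~Smajlovi\'c and H.~Then, \emph{On the
distribution of eigenvalues of Maass forms on certain moonshine groups}, Math.
Comp. \textbf{83} (2014), 3039--3070; arXiv:1301.1574.

\bibitem[Ka76]{Ka76} T.~Kato, \emph{Perturbation Theory for Linear Operators},
2nd ed., Springer, 1976.

\bibitem[LP76]{LP76} P.~D.~Lax and R.~S.~Phillips, \emph{Scattering Theory for
Automorphic Functions}, Princeton University Press, 1976.

\bibitem[LS94]{LS94} W.~Luo and P.~Sarnak, \emph{Number variance for arithmetic
hyperbolic surfaces}, Comm. Math. Phys. \textbf{161} (1994), 419--432.

\bibitem[Ma92]{Ma92} P.~Major, \emph{Poisson law for the number of lattice
points in a random strip with finite area}, Probab. Theory Related Fields
\textbf{92} (1992), 423--464.

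\bibitem[PS91]{PS91} R.~Phillips and P.~Sarnak, \emph{The spectrum of Fermat
curves}, Geom. Funct. Anal. \textbf{1} (1991), 80--146.

\bibitem[Ru05]{Ru05} Z.~Rudnick, \emph{A central limit theorem for the spectrum
of the modular domain}, Ann. Henri Poincar\'e \textbf{6} (2005), 863--883.

\bibitem[Sa03]{Sa03} P.~Sarnak, \emph{Spectra of hyperbolic surfaces}, Bull.
Amer. Math. Soc. \textbf{40} (2003), 441--478.

\bibitem[Se90]{Se90} A.~Selberg, \emph{Remarks on the distribution of poles of
Eisenstein series}, Israel Math. Conf. Proc. \textbf{3} (1990), 251--278.

\bibitem[Si91]{Si91} Ya.~G.~Sinai, \emph{Poisson distribution in a geometric
problem}, Adv. Soviet Math. \textbf{3} (1991), 199--214.

\bibitem[YC04]{YC04} Y.~Yomdin and G.~Comte, \emph{Tame Geometry with
Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
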